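\documentclass[12pt,a4paper]{article}
\usepackage{theorem,latexsym,amsfonts,amssymb,amsmath}
\theoremstyle{change}
\theorembodyfont{\rm}
\newtheorem{prop}{Proposition:}[section]
\newtheorem{coro}[prop]{Corollary:}
\newtheorem{defi}[prop]{Definition:}
\newtheorem{lemm}[prop]{Lemma:}
\newtheorem{theo}[prop]{Theorem:}
\newtheorem{nr}[prop]{}
\newenvironment{proof}{\par\noindent\textbf{Proof:}}{\hfill\ensuremath{\square}\par}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\holim}{holim}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cS{\mathcal{S}}

\begin{document}
\title{\textbf{The Homeomorphism Group Problem\\ in Dimensions Four and Higher}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The homeomorphism group of a compact manifold is locally contractible, and hence numerably contractible. The Homeomorphism Group Problem asks whether it is an absolute neighborhood retract. We show that the answer is negative for every manifold of every dimension $n\ge4$. In each of these dimensions we also exhibit a handlebody whose group of boundary-fixing homeomorphisms does not have the homotopy type of a $CW$-complex. The proof is a parametrized shrinking argument. In even dimensions, four included, the obstruction comes from the odd Casimir tensor of the queer Lie superalgebra.
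\end{abstract}

\section{Introduction}
The homeomorphisms of a manifold $M$ form a metrizable group $\Homeo(M)$ under the compact-open topology. Let $\Homeo_\partial(M)$ be the subgroup fixing the boundary pointwise. \v Cernavski\u\i\ \cite{Ce} and Edwards and Kirby \cite{EK} proved:

\begin{theo}\label{1_1}
If $M$ is compact, $\Homeo(M)$ and $\Homeo_\partial(M)$ are locally contractible.
\end{theo}

So these groups are numerably contractible, or \textit{Dold spaces}. Schwamberger and Vogt \cite{SV} show that Dold spaces are a good setting for turning weak equivalences into genuine ones. They also note that a Dold space need not be of $CW$ type, their example being the suspension of a convergent sequence. One would like to know whether this gap contains spaces that arise naturally in geometric topology, and homeomorphism groups are the obvious candidates.

The question is usually posed in its local form, the \textit{Homeomorphism Group Problem} \cite{West}, \cite{BMSY}: is $\Homeo(M)$ an absolute neighborhood retract (ANR), or equivalently a Hilbert manifold, for compact $M$? The known positive answers are due to Anderson, to Luke and Mason \cite{LM}, and to Ferry \cite{Fe} and Toru\'nczyk:

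\begin{theo}\label{1_2}
$\Homeo(M)$ is an ANR if $M$ is a compact manifold of dimension $1$ or $2$, or a compact Hilbert cube manifold.
\end{theo}

We prove that the opposite holds from dimension four on.

\begin{theo}\label{1_3}
Let $M$ be any non-empty topological manifold of dimension $n\ge4$. Then neither $\Homeo(M)$ nor $\Homeo_\partial(M)$ is an ANR.
\end{theo}

This follows from a global statement.

\begin{theo}\label{1_4}
Let $n\ge4$, and let $W$ be the boundary connected sum of three copies of $S^1\times D^{n-1}$ and three copies of $S^{n-2}\times D^2$. Then $\Homeo_\partial(W)$ does not have the homotopy type of a $CW$-complex.
\end{theo}

\begin{coro}\label{1_5}
The group $\Homeo_\partial(W)$ and all its iterated loop spaces are Dold spaces, but its $CW$-approximation is not a homotopy equivalence.
\end{coro}

We say nothing about dimension three, and we do not decide whether $\Homeo(M)$ has $CW$ type when $M$ is closed.

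For the proof we construct two handlebody bundles with the same boundary over a finite complex $B$. After a base change the difference between them splits into smaller copies of itself. Iterating, we obtain a tower of finite complexes over $B$ such that the bundles are isomorphic over the inverse limit but over no finite stage. The construction needs a twisting operator which is not nilpotent and whose powers can be cut in two. In odd dimensions a single chord between two strands provides one. In even dimensions the operator is nilpotent on a single chord, and much of Section 3 is devoted to finding a substitute.

The shrinking is modelled on Bing's \cite{Bi}. Essential maps which survive along a tower with unexpectedly good limit go back to Kahn and Taylor \cite{Ta}; Cauty's linear space which is not an absolute retract \cite{Ca} is in the same tradition. Our bundles are assembled from the barbells of Budney and Gabai \cite{BG}, and the moves we apply to them are family versions of clasper moves \cite{Ha}, \cite{Wa}. The odd Casimir tensor is due to Sergeev \cite{Se}, and Barannikov used the queer superalgebra to produce classes in graph complexes \cite{Ba}. The sliding argument in \ref{3_4}.2 is adapted from Vogel \cite{Vo}, and \ref{3_8} is a simple case of the smoothing theory for embedding calculus in \cite{BW}.

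Section 2 fixes notation. In Section 3 we construct a homotopy class which is idempotent up to twisting. Section 4 turns it into a self-similar pair of bundles, which we shrink in Section 5. Section 6 contains the proofs of \ref{1_3}, \ref{1_4} and \ref{1_5}.

\section{Handlebodies and twists}
Throughout $n\ge4$, and homology has rational coefficients. Manifolds and embeddings are smooth unless we say otherwise; corners are rounded as usual. A homology class is \textit{spherical} if it lies in the image of $\pi_\ast\otimes\mathbb{Q}$. For a connected $H$-space this map is injective, and its image consists of the primitive classes.

\begin{nr}\label{2_1} \textbf{The manifolds:}
Let $D\subset\mathbb{R}^{n-1}$ be the unit disc. We call the last coordinate $\rho$ of $D\times\mathbb{R}$ the \textit{level}. Fix $r\ge1$. Let $N\subset D\times[-1,0]$ be the union of disjoint tubes around $r$ trivial arcs with both feet at level $0$. Let $N+2$ be its translate, with cores $A_1,\ldots,A_r$. Let $N'\subset D\times[-1,0]$ be its mirror image, with feet at level $-1$ and cores $A'_1,\ldots,A'_r$.

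Remove $N'$ from $D\times[-1,0]$ to obtain $Q$, and remove $N+2$ from $D\times[1,2]$ to obtain $R$. For $X\in\{N,Q\}$ put
$$V_X=X\cup(D\times[0,1])\cup R .$$
The three parts are the \textit{left end}, the \textit{bar} and the \textit{right end}. We write $V=V_N$, and $V[s,t]$ for its part between the levels $s$ and $t$.

Thus $V$ is a boundary connected sum of $r$ copies each of $S^1\times D^{n-1}$ and $S^{n-2}\times D^2$, while $V_Q$ is the complement of a trivial string link in the ball $D\times[-1,2]$. Both are products with an interval. So stacking makes the weak homotopy types
$$Y_X=B\Diff_\partial(V_X),\qquad Y^t_X=B\Homeo_\partial(V_X)$$
into connected $H$-spaces. We drop the subscript if $X=N$.
\end{nr}

\begin{nr}\label{2_2} \textbf{The operations:}
Let $\cE(X,X')$ be the space of embeddings $V_X\to V_{X'}$ which are the identity near $R$. Replacing the image by a bundle gives maps $\cE(X,X')\times Y_X\to Y_{X'}$.

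The left end of $V+2$ fits into the tubes missing from $R$. Hence $V_X\cup(V+2)$ is a copy of $V_X$ with a bar of length $3$. Rescaling the bar, we get embeddings
$$j_1:V_X\to V_X,\qquad j_2:V\to V_X$$
with disjoint interiors. The right end of $j_1$ and the left end of $j_2$ together fill the middle third of the bar. Replacing both images gives a map $J:Y_X\times Y\to Y_X$, and similarly for $Y^t$.

Let $\cL$ be the space of embeddings of $N+2$ in $Q\cup(D\times[0,2])$ which are standard near the feet and isotopic to the inclusion. Taking complements gives $c:\cL\to Y_Q$. An element of $\cL$ also determines one of $\cE(N,Q)$: in the picture $V_Q\cup(V+2)$, send the left end of $V+2$ to the given tubes. For homology classes $b$ of $\cL$, $\lambda$ of $\cE(Q,N)$ and $f$ of $\cE(Q,Q)$ the definitions give
\begin{equation}\label{formal}
J(c(b),z)=bz,\qquad J(\lambda z,z')=\lambda J(z,z'),\qquad f\,c(b)=c(fb).
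\end{equation}
\end{nr}

\begin{nr}\label{2_3} \textbf{The twist:}
Let $K=SO(n-1)$ and let $p:K\to S^{n-2}$ be the orbit map. A loop $\gamma\in\Omega K$ acts on $V_X$ by $(x,\rho)\mapsto(\gamma(\rho)x,\rho)$ on the bar and by the identity on the ends. So $\Omega K$ acts on $Y_X$, $Y_X^t$ and $\cL$, fixing the base points.

Choose $u\in\pi_{\delta+1}(K)$ as follows. If $n$ is odd, $\delta=n-3$ and $u$ is the clutching class of $TS^{n-1}$; it dies in $SO(n)$. If $n$ is even, $\delta=2n-6$ and $u$ is any class with $p_\ast u$ of infinite order; it exists because $\pi_{2n-6}(SO(n-2))$ is finite. In both cases $\delta$ is even and $p_\ast u$ has infinite order.

Let $T\in H_\delta(\Omega K)$ be a non-zero rational multiple of the class determined by $u$; we normalize it in \ref{3_1}. It is primitive. A twist can be supported in any interval of the bar. Therefore $T$ commutes with the action of $\cE(X,X')$, and
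\begin{equation}\label{central}
J(Tz,z')=J(z,Tz')=TJ(z,z').
\end{equation}
Any family of operators fixing the base point preserves spherical classes of positive degree, because $P_+\wedge S^k$ is a suspension for $k\ge 1$. This applies to $T$ and to the classes of $\cE(X,X')$.
\end{nr}

\section{Chord diagrams}
Let $\cS$ be the space of unframed string links with $2r$ strands in the ball $D\times[-1,2]$. It receives a map from $\cL$. The same notation will serve for other numbers of strands. Put $a=n-3$.

\begin{nr}\label{3_1} \textbf{Resolutions:}
At a transverse double point one branch can be pushed off the other in an $a$-sphere of normal directions. We say that it is \textit{moved round} the other. A link with $k$ double points thus gives a cycle $(S^a)^k\to\cS$. We orient it by ordering the double points and the two branches at each of them. By general position its class depends only on the chord diagram. For odd $n$ the orderings are immaterial. For even $n$, exchanging two chords, or the two ends of a chord, changes the sign.

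Moving a branch round a tube containing several branches gives the sum of the individual moves, with signs determined by their directions. So any family obtained by performing such moves in disjoint balls is a signed sum of chord diagrams.

Where $m$ branches run parallel we can insert braids, so that the algebra $H_\ast(\Omega\Conf_m(\mathbb{R}^{n-1}))$ acts. Its generator $t_{ij}$ of degree $a$ moves the $i$-th branch round the $j$-th. With graded commutators and distinct indices,
$$t_{ji}=(-1)^{n-1}t_{ij},\qquad [t_{ij},t_{kl}]=0,\qquad [t_{ij},t_{ik}+t_{jk}]=0.$$
The last is the four-term relation. Moreover $t_{12}$ acts as zero directly above a cap joining the branches $1$ and $2$, because the cap can follow its end points. This is the one-term relation.

Put $y_{ijk}=[t_{ij},t_{ik}]$. For even $n$ it is symmetric in its indices. If the branches are placed on a line in $D$, the map $K\to\Conf_m$ factors through $p$. So we can normalize $T$ to act as the central element
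$$\Theta=\sum_{i<j}t_{ij}\quad(n\textrm{ odd}),\qquad
\Theta=\Big(\sum_{i<j}t_{ij}\Big)^2=\sum_{i<j}t_{ij}^2+\sum_{i<j<k}y_{ijk}\quad(n\textrm{ even}).$$
\end{nr}

We use the following result on configuration space integrals. It was proved for knots in \cite{CCL}. The integration map is extended to string links in \cite{KMV}, and its evaluation on resolutions is the same local computation. Compare also the collapse theorem of \cite{ST}.

\begin{theo}\label{3_2}
Let $n\ge4$. A linear function on oriented chord diagrams with $k$ chords which respects the sign rules and the one-term and four-term relations is the evaluation of a cohomology class of $\cS$ on the resolution cycles.
\end{theo}

\begin{nr}\label{3_3} \textbf{Fingers:}
Choose $r$ thin parallel tubes along the bar, called \textit{rods}. Let $A_i$ send a finger through the $i$-th rod, and move its tip round $A_i'$. This defines a class
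$$\iota\in H_{ra}(\cL).$$
We use the same letter for its image in $\cS$. The double point can be slid along the rod. So in $\cS$ we may equally let both strands send fingers whose tips meet at any given level.

Suppose a strand $1$ sends a finger whose tip is moved round a strand $2$ and whose body is moved round a strand $3$. We call this class a \textit{tripod}. Its chord diagram expansion is $\pm y_{123}$. Hence \textit{up to sign a tripod is unchanged when the strands are permuted}: $2$ and $3$ can be exchanged by the formula, and $1$ and $2$ by sliding. The strands $2$ and $3$ may be tubes containing several branches.

For $r=1$ let $1,2$ be the sides of the finger, and let $3$ be a branch of $A_1'$ running parallel to them above the tip. Put $s=t_{13}+t_{23}$. Up to sign, $\iota$ is $t_{23}$ applied to the trivial link. The element $\Theta$ for all three branches is $t_{12}+s$ or $t_{12}^2+s^2$. It is central and kills the trivial link. Therefore
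\begin{equation}\label{single}
T\iota=-s\iota\quad(n\textrm{ odd}),\qquad T\iota=-s^2\iota\quad(n\textrm{ even}).
\end{equation}
\end{nr}

\begin{lemm}\label{3_4}
The following hold in $H_\ast(\cS)$.
\begin{enumerate}
\item If $n$ is odd and $r=1$, or if $n$ is even and $r=3$, then $T^k\iota\ne0$ for all $k$.
\item If $n$ is even and $r=1$, then $T^2\iota=0$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Let $U$ be a super vector space and $C\in\End(U)\otimes\End(U)$. Placing $C$ on each chord and multiplying along the strands, with Koszul signs, assigns to each diagram an element of $\End(U)^{\otimes2r}$. Chord ends on the two sides of a finger act on the factor $\End(U)$ of that finger as they act on $U\otimes U^\ast$.

For odd $n$ take $U=\mathbb{C}^2$ and the flip $C$. The four-term relation holds. The usual correction, which replaces each chord with both ends on one strand by itself minus twice its omission, ensures the one-term relation. Then $T$ acts by $f\mapsto\pm(\mathrm{tr}f-2f)$, which is not nilpotent. Apply \ref{3_2}.

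For even $n$ take $U=\mathbb{C}^{4|4}$ with an odd operator $\Pi$ satisfying $\Pi^2=-1$. Let $\mathfrak{q}\subset\End(U)$ be the supercommutant of $\Pi$, so that $\End(U)=\mathfrak{q}\oplus\mathfrak{q}\Pi$. With the super flip $\tau$ put
$$C=\tau\circ(\Pi\otimes1-1\otimes\Pi).$$
Then $C$ is odd, $\tau C\tau=-C$ and $C^2=2$. It supercommutes with $\Pi\otimes1$ and $1\otimes\Pi$, so it lies in $\mathfrak{q}\otimes\mathfrak{q}$. Contracting it with $f$ gives $\pm[\Pi,f]$, so it is non-degenerate there. It is $\mathfrak q$-invariant, which is the four-term relation. Multiplying its two factors gives $0$, since $1$ and $\Pi$ have supertrace $0$. So \ref{3_2} applies.

By non-degeneracy it suffices to show that $\Theta$, taken over the six sides of the fingers, is not nilpotent on $\mathfrak{q}^{\otimes3}$. It commutes with right multiplication by $\Pi$ in each factor. So it suffices to show that it is not nilpotent on $\End(U)^{\otimes3}=U^{\otimes3}\otimes U^{\ast\otimes3}$.

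Write $U=U_1\oplus\ldots\oplus U_4$ with $\Pi$-invariant summands of dimension $1|1$, and put $U'=U_1\oplus U_2\oplus U_3$. On the subspace $U'^{\otimes3}\otimes U_4^{\ast\otimes3}$ every chord between a factor $U$ and a factor $U^\ast$ vanishes, because it factors through the pairings $\langle\xi,v\rangle$ and $\langle\xi,\Pi v\rangle$. The other chords preserve the subspace. So $\Theta$ acts on it as $\Theta'\otimes1+1\otimes\Theta''$, where
$$\Theta'=6+[C_{13},C_{23}]=6+2(g+g^{-1}),\qquad g=\tfrac12C_{13}C_{23}.$$
The operator $g$ cyclically permutes the subspaces $U_1\otimes U_2\otimes U_3$, $U_2\otimes U_3\otimes U_1$ and $U_3\otimes U_1\otimes U_2$. Hence it has three eigenvalues differing by cube roots of unity. So $\Theta'$ has two distinct eigenvalues, and $\Theta$ is not nilpotent.

(2) Let $y$ be a tripod on three caps. Let $T_i$ twist the pair of feet of the $i$-th cap, with the level directed away from the cap. Describe $y$ as a finger from cap $1$ to cap $2$, inside a rod which is moved round cap $3$. Then $T_1$ and $T_2$ twist this rod in opposite directions. Since $n$ is even, $(x,\rho)\mapsto(-x,1-\rho)$ is a rotation. It conjugates the twist by $\gamma$ to the twist by the reversed loop, and reversal acts on $T$ by $-1$. So $T_1y=-T_2y$. By the symmetry of tripods also $T_2y=-T_3y$ and $T_3y=-T_1y$. Hence $T_1y=0$.

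Now $s\iota$ is a tripod whose second and third strands are consecutive portions of $A_1'$. Thus $Ts\iota=0$, and (\ref{single}) gives $T^2\iota=-sTs\iota=0$.
\end{proof}

\vspace{1ex}
\textit{From now on $r$ is the least number for which $T^k\iota\neq0$ in $H_\ast(\cS)$ for all $k$.} So $r=1$ if $n$ is odd, and $r\in\{2,3\}$ if $n$ is even.

\begin{lemm}\label{3_5}
Spherical classes of $\cL$ of large degree are determined by their images in $H_\ast(\cS)$. For large $m$ the class $T^m\iota\in H_\ast(\cL)$ is spherical.
\end{lemm}

\begin{proof}
Both $\cL$ and $\cS$ are connected $H$-spaces under stacking. The space $\cL$ is a component of the fiber of the map which sends a framed link to its strands $A'_i$, and this map has a section. Forgetting the framings has fiber $(\Omega K)^{2r}$, whose rational homotopy is bounded. This proves the first claim.

For $I\subset\{1,\ldots,r\}$ let $\iota_I$ be the class in which only the fingers in $I$ are used. Its reduced coproduct involves only the $\iota_{I'}$ with $\emptyset\ne I'\subsetneq I$, and $T$ acts on tensor products as a derivation. By induction on $I$, the class $T^m\iota_I$ is primitive for large $m$. If $I$ is proper, it is then zero for large $m$, by the first claim and the minimality of $r$. This continues the induction.
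\end{proof}

\vspace{1ex}
A \textit{framed knot} is a self-embedding of the bar which is the identity near its two faces. Framed knots act on $V_X$ and on $\cL$, and twists are examples.

\begin{lemm}\label{3_6}
There is a $\delta$-sphere $\kappa$ of framed knots which is nullhomotopic as a family of framed immersions and satisfies $\kappa\iota=q\,T\iota$ in $H_\ast(\cS)$ for some rational $q\ne0$.
\end{lemm}

\begin{proof}
For odd $n$ take the twists given by $u$, which dies in $SO(n)$.

For even $n$ let the axis of the bar make a zigzag. Insert the Samelson product $y_{123}$ in its three parallel portions, with constant framing. Braids can be straightened through immersions, so the family is nullhomotopic as required.

On a cable of parallel branches $\kappa$ acts as $\pm\sum_{i,j,k}y_{ijk}$, where a repeated index stands for consecutive points of one branch. For $i\neq j$ the class $y_{iij}$ is the sum of $t_{ij}^2$ and the diagram with two crossing chords. So is $y_{ijj}$, but with the crossing chords in the opposite order. Hence $y_{iij}+y_{ijj}=2t_{ij}^2$, and
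$$\pm\kappa=6\,\Theta+\sum_iy_{iii}.$$
Each term $y_{iii}$ ties a local knot in one branch. On the two sides of a finger these local knots cancel. Indeed, their sum is the value of $\pm\kappa-6T$ on a finger whose tip does nothing, and such a finger can be withdrawn. So $\kappa\iota=\pm6T\iota$.
\end{proof}

\vspace{1ex}
The next result says that a power of the twist can be cut in two.

\begin{prop}\label{3_7}
There are $k\ge1$ and $\lambda\in H_\ast(\cE(Q,N))$ with $\iota\lambda\iota=T^k\iota$ in $H_\ast(\cS)$.
\end{prop}

\begin{proof}
We first describe $\iota\lambda\iota$. In the left factor we slide the double points so that $A'_i$ sends the finger. As the parameter varies, this finger sweeps out a \textit{lollipop}: a stick along the $i$-th rod, ending on a meridian $(n-2)$-sphere of the $i$-th tube of $N$. The complement of the $r$ lollipops in a cylinder is a regular neighborhood of $N$ together with the right face. Hence a class $\lambda$ is given by a family of embeddings of $Q$ in this complement.

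Now $Q$ is a regular neighborhood of its right face together with $r$ arcs, the \textit{tethers}, each ending on an $(n-2)$-sphere, its \textit{cuff}. In $\iota\lambda\iota$ the strand $A_i$ sends a finger along the $i$-th tether, and its tip is moved round whatever passes through the $i$-th cuff. The tip of the finger of $A_i'$ is moved round whatever passes through the sphere of the $i$-th lollipop.

Let $n$ be odd. Lead the tether once through the sphere of the lollipop, and let the cuff encircle the stick. Then the tip of each finger is moved round the body of the other. Expanding gives $\pm2(D_\parallel-D_\times)$, where $D_\parallel$ and $D_\times$ are the diagrams with two parallel and two crossing chords between the strands. By (\ref{single}), $T\iota=\pm(D_\parallel-D_\times)$. So we can take $k=1$.

Let $n$ be even. On the $r$ rods, $T$ acts as
$$\Big(\sum_{i<j}t_{ij}\Big)^2+\sum_iT_i .$$
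Here $t_{ij}$, which we call a \textit{rung}, moves the $i$-th rod round the $j$-th, and $T_i$ twists the $i$-th rod. Expand $T^k\iota$ into words. The rungs of a word form a graph on $\{1,\ldots,r\}$, and its components form a partition.

Let $\pi$ be a partition with at least two blocks. The words whose partition refines $\pi$ add up to $(\sum_{I\in\pi}T_I)^k\iota$, where $T_I$ twists the rods of the block $I$ together. For large $k$ this vanishes, by the minimality of $r$. By induction on $\pi$, the words with partition exactly $\pi$ add up to zero. So $T^k\iota$ is a combination of words with connected graph. The $T_i$ are central, and by \ref{3_4}.2 we may omit all words containing some $T_i^2$. For large $k$ the remaining words have at least $r$ rungs. It suffices to treat one such word $w$.

A connected graph with at least $r$ edges allows us to assign distinct incident rungs to the $r$ rods. Choose an assignment for which the sum of the levels of the assigned rungs is least. Then every unassigned rung lies to the right of the rungs assigned to its two rods.

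In $w\iota$ let the fingers of $A_i$ and $A'_i$ meet just to the left of the rung assigned to $i$. Near this rung we see a tripod. The tip of the finger of $A_i$ is moved round the tip of the finger of $A_i'$, and its body is moved round another rod. By \ref{3_3} we may exchange the two roles at the cost of a sign, and we do this for each $i$. Now the tip of the finger of $A'_i$ is moved round the body of the finger of $A_i$. The latter continues along the assigned rung, and its tip is moved round the other rod.

This is a class $\iota\lambda_w\iota$. The $i$-th tether runs along the $i$-th rod, passes through the sphere of the $i$-th lollipop, turns along the assigned rung, and ends on a cuff around a tether or a stick. The unassigned rungs move tethers round tethers, and the factors $T_i$ twist tethers. The lollipops stay fixed throughout.
\end{proof}

\begin{lemm}\label{3_8}
For large $m$ the class $c(T^m\iota)$ is non-zero in $H_\ast(Y^t_Q)$.
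\end{lemm}

\begin{proof}
Otherwise a non-zero multiple of $T^m\iota$ is represented by a sphere of links whose complements form a bundle that is topologically trivial relative to the boundary. By the Alexander trick its class $\zeta\in\pi_\ast(\cS)$ is nullhomotopic through injective continuous maps, standard near the boundary. We show that $\zeta$ is represented by knots tied inside the standard tubes $N'$ and $N+2$. These are fixed by twists. So $T^{m+1}\iota=0$ in $H_\ast(\cS)$, a contradiction.

Choose disjoint sets $I_0,\ldots,I_j$, each consisting of one interior interval of every strand. For $S\subset\{0,\ldots,j\}$ let $E_S$ be the space of embeddings in the ball of the strands with the $I_s$, $s\in S$, removed. Let $E^t_S$ be the corresponding space of injective continuous maps. All maps are standard near the boundary. Let $G_S\subset E_S$ and $G^t_S\subset E^t_S$ consist of the maps which keep each strand in its own tube.

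If $S\neq\emptyset$, the source is a disjoint union of intervals. We shrink those which meet the boundary into their standard parts, and the others towards their midpoints. This shows that all four spaces fiber over configuration spaces, with products of spaces of germs as fibers. So the homotopy fibers of $G_S\to G^t_S$ and $E_S\to E_S^t$ are weakly equivalent under the inclusion: both are products of copies of the homotopy fiber from smooth to continuous germs.

The same then holds for the homotopy limits over $S\ne\emptyset$. As $\zeta$ dies in $\holim E_S^t$, its image in $\holim E_S$ comes from $\holim G_S$. Since the codimension is at least three, the connectivity of $E_\emptyset\to\holim E_S$ and $G_\emptyset\to\holim G_S$ tends to infinity with $j$ \cite{GK}. So $\zeta$ comes from $G_\emptyset$.
\end{proof}

\vspace{1ex}
The following proposition is all that we need from this section.

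\begin{prop}\label{3_9}
There are $l\ge1$ and a non-zero spherical class $\beta\in H_d(Y)$, $d\geq2$, such that
\begin{enumerate}
\item $J(\beta,\beta)=T^l\beta$ and $\kappa\beta=q\,T\beta$,
\item $T^i\beta\ne0$ in $H_\ast(Y^t)$ for all $i\ge0$,
\item $j_1\beta=0$ in $B\Diff_\partial(V[-1,\frac23])$ and $j_2\beta=0$ in $B\Diff_\partial(V[\frac13,2])$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $b=T^m\iota$ with $m$ large, and $l=m+k$. By \ref{3_6} and \ref{3_7} we have $\kappa b=qTb$ and $b\lambda b=T^lb$ in $H_\ast(\cS)$. All these classes are spherical in $\cL$, so by \ref{3_5} the equations hold there.

Put $\beta=\lambda\,c(b)$. By (\ref{formal}) and (\ref{central}),
$$J(c(b),T^i\beta)=c(T^ib\lambda b)=c(T^{i+l}b).$$
This gives (2), by \ref{3_8}. Taking $i=0$ and applying $\lambda$ gives the first equation of (1). The second holds because $\kappa$ and $\lambda$ can be supported in disjoint parts of $V_Q$.

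Finally, $\beta$ is $T$ applied to a homology class. On $V[-1,\frac23]$ and on $V[\frac13,2]$ a twist can be slid off the free face. So $T$ acts as zero on their classifying spaces, which gives (3).
\end{proof}

\section{Gluing problems}
\begin{defi}\label{4_1}
A \textit{problem} over a compact space $P$ is a triple $\eta=(E,E',\varphi)$. Here $E$ and $E'$ are bundles of compact $n$-manifolds over $P$, and $\varphi$ is the germ of an isomorphism between neighborhoods of their boundaries which locally in $P$ extends to an isomorphism $E\to E'$. A \textit{solution} is a topological bundle isomorphism $E\to E'$ which agrees with $\varphi$ on the boundary. We write $\bar\eta=(E',E,\varphi^{-1})$.

Given problems $\eta_i=(E_i,E_i',\varphi_i)$ and fiberwise embeddings $E_i\to E$ with disjoint interiors, we can \textit{reglue} $E$ by replacing each $E_i$ with $E_i'$. If the resulting problem is isomorphic to $\eta$, we say that $\eta$ \textit{reduces} to the \textit{pieces} $\eta_i$.
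\end{defi}

A reduction provides embeddings $E'_i\to E'$ and an isomorphism between the complements of the interiors of the pieces. Reductions can be composed, and they are compatible with $\eta\mapsto\bar\eta$. Over a polyhedron, isotopic embeddings give isomorphic problems, and smooth problems with $E=P\times V$ are classified by maps $P\to Y$. By uniqueness of collars, such a problem is solvable iff $P\to Y^t$ is nullhomotopic.

\begin{nr}\label{4_2} \textbf{The model:}
For $g\in K$ let $V(g)$ be $V$ with its right end rotated by $g$. A map $g:P\to K$ thus defines a bundle $V(g)$. A homotopy $g_t$ defines a level-preserving isomorphism $V(g_0)\cong V(g_1)$, which rotates the level $\rho\in[0,1]$ by $g_\rho g_0^{-1}$. The embeddings $j_1$ and $j_2$ have twisted versions
\begin{equation}\label{twisted}
g_1j_1g_1^{-1}:V(g_1)\to V(g_1g_2),\qquad g_1j_2:V(g_2)\to V(g_1g_2).
\end{equation}

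We now replace $\beta$ by a multiple which is the class of a map $S^d\to Y$ and for which \ref{3_9}.3 holds in homotopy groups. From now on \ref{3_9}.1 holds up to non-zero rational factors. Put
$$B=K\vee S^d,$$
and let $h:B\to K$ collapse the sphere. Let $\xi$ be the problem over $B$ with first component $V(h)$ which is trivial over $K$ and is given by $\beta$ over $S^d$.

The homotopy fiber of $h$ is $F\simeq(\Omega K)_+\wedge S^d$. Let $\alpha\in H_d(F)$ be the class of the sphere. Over $F$ the bundle $V(h)$ is trivialized. So $\xi$ is classified there by an $\Omega K$-equivariant map $\psi:F\to Y$ with $\psi_\ast\alpha=\beta$. The $i$-fold Whitehead product $[u,[u,\ldots,[u,\mathrm{id}_{S^d}]\ldots]]$ lifts to a class $w_i\in\pi_\ast(F)$. Its Hurewicz image is a non-zero multiple of $T^i\alpha$.
\end{nr}

\begin{lemm}\label{4_3}
Let $Z=Z'\cup e$ be a finite complex, and let $g:Z\to K$ have the value $1$ on the cell $e$. Let $\eta$ be a smooth problem with first component $V(g)$ which is smoothly solved over $Z'$. Suppose that its obstruction class on $e$ is $m\,\psi_\ast w_i$ for an integer $m$. Then there is a map $\mu:Z\to B$ with $h\mu\simeq g$ and an isomorphism $\mu^\ast\xi\cong\eta$ which preserves levels in the first component.
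\end{lemm}

\begin{proof}
Let $\mu$ be $g$ outside a disc in $e$, and let it represent $mw_i$ on the disc. The lift to $F$ provides the homotopy $h\mu\simeq g$, and hence the isomorphism of first components. Both problems are now solved outside the disc, with the same obstruction class.
\end{proof}

\begin{prop}\label{4_4}
Let $S=S^{d+\delta}$. After replacing $\beta$ by a multiple, there are maps
$$\mu:B\times B\to B,\qquad \mu_-,\mu_+:S\times B\to B,\qquad\sigma:B\to B$$
with the following properties. In each case a piece is the pullback of $\xi$ along the projection to a factor $B$.
\begin{enumerate}
\item $\mu^\ast\xi$ reduces to two pieces, which occupy the same levels as under (\ref{twisted}).
\item $\mu_-^\ast\xi$ reduces to one piece. Its left end lies in the middle third of the bar, and its right end lies in the right end. The mirror statement holds for $\mu_+$.
\item $\sigma^\ast\bar\xi$ reduces to $\xi$.
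\end{enumerate}
\end{prop}

\begin{proof}
(1) Over $B\times B$ put $g(b_1,b_2)=h(b_1)h(b_2)$, and reglue $V(g)$ along (\ref{twisted}) by the two pullbacks of $\xi$. By \ref{3_9}.3 there is a based solution $\chi_y$, $y\in S^d$, of $j_1\beta$ inside $V[-1,\frac23]$. It solves our problem over $B\times K$. The based solution of $j_2\beta$ inside $V[\frac13,2]$, rotated by $h(b_1)$, solves it over $K\times B$. Both solutions are the identity over $K\times K$.

Only the top cell of $S^d\times S^d$ remains. Its obstruction class $\theta$ has Hurewicz image $J(\beta,\beta)$. By \ref{3_9}.1 there are non-zero integers with $m'\theta=m\,\psi_\ast w_l$. Replacing $\beta$ by $m'\beta$ multiplies $\theta$ by $m'^2$ and $\psi_\ast w_l$ by $m'$. Then \ref{4_3} applies.

(2) Shrink the middle third of the bar slightly in the radial direction, so that $j_2$ takes the left end into the interior of $V$. Let $\cF$ be the space of embeddings $V[-1,\frac12]\to V[-1,\frac56]$ which agree with $j_2$ near the right face and take the left end into the interior. Extended by $j_2$, they give self-embeddings of every $V(g)$. Restriction to the left end is a fibration $\varrho$ on $\cF$, by isotopy extension.

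The embeddings $f_y=\chi_yj_2$ form a based family $f:S^d\to\cF$, which acts on $H_\ast(Y)$ by $fz=J(\beta,z)$. Support $\kappa$ between the levels $0$ and $\frac12$, and consider
$$S^\delta\times S^d\to\cF,\qquad(x,y)\mapsto f_y\circ\kappa_x .$$
Its composite with $\varrho$ does not depend on $x$.

We claim that its restriction to $S^\delta\times\ast$ is nullhomotopic within the fiber of $\varrho$. These embeddings extend over the full cylinder $D\times[-1,\frac12]$. The space of embeddings of this cylinder with prescribed right face is contractible. It fibers over the space of embeddings of the ball $D\times[-1,0]$, which is equivalent to a frame bundle. So the fiber is equivalent, by taking derivatives along the axis, to the loop space of that frame bundle. The claim follows because $\kappa$ is nullhomotopic through framed immersions.

We thus obtain a map $S^\delta_+\wedge S^d\to\cF$ whose composite with $\varrho$ factors through the projection to $S^d$. On the summand $S$ of $S^\delta_+\wedge S^d\simeq S\vee S^d$ it gives a class $\omega\in\pi_{d+\delta}(\cF)$ with Hurewicz image $f\kappa$ and with $\varrho_\ast\omega=0$. So we can represent $\omega$ by embeddings which all agree with $j_2$ on the left end.

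Over $S\times B$ reglue $V(h)$ by $\xi$ along $\omega$. The problem is trivial over $S\times K$, and it is solved over $\ast\times B$ by \ref{3_9}.3. The remaining obstruction class has Hurewicz image
$$f\kappa\beta=J(\beta,\kappa\beta),$$
a non-zero multiple of $T^{l+1}\beta$. After replacing $\omega$ by a multiple, \ref{4_3} gives $\mu_-$.

For $\mu_+$ exchange left and right, use the solution of $j_2\beta$, and conjugate the embeddings by $h$.

(3) Let $\sigma$ be the identity on $K$ and have degree $-1$ on $S^d$. Write $V$ as a product with an interval. Its lower and upper halves are images of embeddings isotopic to the identity, and regluing both halves represents addition in $\pi_d(Y)$.

We may assume that $\xi$ and $\sigma^\ast\xi$ are trivial over a disc around the base point of $S^d$. We may also assume that over the rest of $S^d$ the problem $\sigma^\ast\xi$ is supported in the lower half. Embed $V(h)$ in the second component of $\sigma^\ast\xi$ by the identity over $K$, onto the upper half outside the disc, and by an isotopy across the disc. Regluing by $\xi$ gives the class $-\beta+\beta=0$ over $S^d$. So it returns the first component of $\sigma^\ast\xi$.
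\end{proof}

\vspace{1ex}
A \textit{word} is a map $\nu:Z\to B$ obtained from $\mathrm{id}_B$ by repeatedly substituting one of $\mu,\mu_\pm,\sigma$ in a factor $B$. So $Z$ is a finite product of copies of $B$ and $S$.

\begin{prop}\label{4_5}
If $\nu$ is a word, $\nu^\ast\xi$ has no solution.
\end{prop}

\begin{proof}
The map $\mu$ covers the multiplication of $K$ up to homotopy. So it induces a map $F\times F\to F$ which is equivariant, up to homotopy, for the multiplication of $\Omega K$. By construction it sends $\alpha\times\alpha$ to a non-zero multiple of $T^l\alpha$. Hence it sends $T^i\alpha\times T^j\alpha$ to a non-zero multiple of $T^{i+j+l}\alpha$. Likewise $\mu_\pm$ sends $[S]\times T^i\alpha$ to a non-zero multiple of $T^{i+l+1}\alpha$, and $\sigma$ sends $T^i\alpha$ to $-T^i\alpha$.

Restrict $\nu$ to the product of the spheres $S^d\subset B$ and $S$ in $Z$. By induction this restriction lifts to $F$ and takes the fundamental class to a non-zero multiple of some $T^i\alpha$. The image $T^i\beta$ of this class in $H_\ast(Y^t)$ is non-zero by \ref{3_9}.2.
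\end{proof}

\section{Shrinking}
Give the total spaces of both components of $\xi$ metrics. The \textit{size} of a subbundle of a pullback is the supremum of the diameters of its fibers.

\begin{lemm}\label{5_1}
For each $\varepsilon>0$ there is a word $\nu:Z\to B$ such that $\nu^\ast\xi$ reduces to the pullbacks of $\xi$ along the projections to the factors $B$, and the first components of all pieces have size less than $\varepsilon$. The same holds with $\nu^\ast\bar\xi$ in place of $\nu^\ast\xi$.
\end{lemm}

\begin{proof}
Call a set \textit{small} if its size is less than $\varepsilon$. All families of embeddings below are compact, and hence uniformly continuous.

Call a self-embedding of $V(h)$ \textit{straight} if it is the identity on the ends and has the form $(x,\rho)\mapsto(s(\rho)x,\ell(\rho))$ on the bar, with $0<s\le1$ and $\ell$ a diffeomorphism of $[0,1]$. It is isotopic to the identity, so $\xi$ reduces to itself along it. We may therefore compose the embeddings of \ref{4_4} with any straight embedding.

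Choose a straight embedding which makes the middle third of the bar small, and apply $\mu_-$. This gives one piece whose left end is small. Inside this piece do the same with $\mu_+$. Now both ends are small, and so are neighborhoods of them. By a further straight embedding we make the rest of the bar thin. We can then cut the piece along levels in the interior of its bar into consecutive segments $C_1,\ldots,C_m$ such that each $C_i\cup C_{i+1}$ is small.

If $m\le2$ we are done. Otherwise choose a straight embedding which takes the middle third of the bar onto $C_2$, and apply $\mu$. The first new piece lies in $C_1\cup C_2$ and is small. The second has its left end in $C_2$, and the rest of it runs through $C_3,\ldots,C_m$ in order. So it is cut into $m-1$ segments with the same property, once we attach a short part of its bar to its left end. We finish by induction on $m$.

For $\bar\xi$, first apply \ref{4_4}.3 and then shrink inside the resulting piece.
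\end{proof}

\begin{prop}\label{5_2}
There is a tower of finite complexes $\ldots\to P_2\to P_1\to P_0=B$ in which every $P_k\to B$ is a word, and such that the pullback of $\xi$ to $P_\infty=\varprojlim P_k$ has a solution.
\end{prop}

\begin{proof}
We construct $P_k$ together with a reduction of the pullback $(E,E',\varphi)$ of $\xi$, refining the preceding one. There is one piece $(E_i,E_i')$ for each factor $B$ of $P_k$. For even $k>0$ the pieces are pullbacks of $\xi$, and the $E_i$ have size less than $1/k$ in $E$. For odd $k$ they are pullbacks of $\bar\xi$, and the $E_i'$ have size less than $1/k$ in $E'$.

To pass from odd to even $k$, apply the second statement of \ref{5_1} to each piece, with $\varepsilon$ chosen by uniform continuity. To pass from even to odd $k$, apply the same statement with the two components exchanged. Since the pieces are nested, their sizes tend to $0$ in both $E$ and $E'$.

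Now pull everything back to $P_\infty$. Let $\Phi_k$ be the isomorphism between the complements of the interiors of the pieces at stage $k$. Put
$$\Gamma_k=\mathrm{graph}(\Phi_k)\cup\bigcup_iE_i\times_{P_\infty}E_i'\ \subset\ E\times_{P_\infty}E'.$$
These sets are compact and decreasing, and they project onto both $E$ and $E'$.

A point $z$ in the interior of $E_i$ is related only to points of $E'_i$. Any other point $z$ is related only to $\Phi_k(z)$ and to points of pieces containing $\Phi_k(z)$. So the fibers of $\Gamma_k\to E$ have diameters tending uniformly to $0$, and the same holds for $\Gamma_k\to E'$. Hence $\bigcap\Gamma_k$ is the compact graph of a bijection $E\to E'$ over $P_\infty$. This bijection is a homeomorphism, and it agrees with $\varphi$ on the boundary.
\end{proof}

\section{Counter examples}
\textbf{Proof of \ref{1_4}:}
The solutions of $\xi$ over the points of $B$ form a locally trivial bundle $\pi:\mathcal{P}\to B$ with fiber $\Homeo_\partial(V)$. Suppose this group has $CW$ type. Then so has $\mathcal{P}$ \cite{Sch}.

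For every space $Z$ of $CW$ type the map $\varinjlim[P_k,Z]\to[P_\infty,Z]$ is bijective \cite{MS}. By \ref{5_2} the projection $P_\infty\to B$ lifts to $\mathcal{P}$. Up to homotopy this lift factors through a map $s:P_k\to\mathcal{P}$. After increasing $k$, the map $\pi s$ is homotopic to the word $P_k\to B$. Lifting the homotopy gives a solution over $P_k$, contradicting \ref{4_5}. So $\Homeo_\partial(V)$ is not of $CW$ type.

Since $r\le3$, there are embeddings $V\to W\to V$ whose composite is isotopic to the identity. Extension by the identity shows that $\Homeo_\partial(W)$ dominates $\Homeo_\partial(V)$. So it is not of $CW$ type either.
\hfill$\square$
\vspace{2ex}

\noindent\textbf{Proof of \ref{1_3}:}
Suppose that $\Homeo(M)$ or $\Homeo_\partial(M)$ is an ANR. We show that $G=\Homeo_\partial(W)$ is then a neighborhood extensor for metric spaces. Thus $G$ is an ANR and has $CW$ type, contradicting \ref{1_4}.

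Let $W^+$ be $W$ with an outer collar attached. It embeds in $\mathbb{R}^n$, and hence in the interior of $M$. Let $A$ be closed in a metric space $Z$, and let $f:A\to G$ be a map. By assumption $f$ extends to a map $g$ from a neighborhood of $A$ to $\Homeo(M)$.

Let $O$ be an open bicollar of $\partial W^+$ disjoint from $W$. By \cite[Thm. 5.1]{EK}, embeddings $O\to M$ close to the inclusion can be deformed continuously to embeddings which are the identity on $\partial W^+$. The deformation is supported in a compact subset of $O$ and keeps the inclusion fixed. Apply it to $g(z)|O$ for $z$ near $A$. On a smaller neighborhood of $A$ we obtain an extension $g'$ of $f$ with values in $\Homeo_\partial(W^+)$.

Let $q_t:W^+\to W$, $t\in[0,1]$, be a homotopy such that $q_0$ collapses the collar and $q_t$ is a homeomorphism for $t>0$. For $z\notin A$ put
$$\hat f(z)=q_t\,g'(z)\,q_t^{-1}\in G,\qquad t=\min(1,\mathrm{dist}(z,A)).$$
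If $z$ tends to $z_0\in A$, then $\hat f(z)q_t=q_tg'(z)$ tends uniformly to $q_0f(z_0)=f(z_0)q_0$, and so does $f(z_0)q_t$. Since $q_t$ is onto, $\hat f(z)$ tends to $f(z_0)$. Hence $\hat f$ extends $f$ continuously.
\hfill$\square$
\vspace{2ex}

\noindent\textbf{Proof of \ref{1_5}:}
In a locally contractible group a neighborhood of the identity can be contracted keeping the identity fixed. So the loop group is again locally contractible. By \ref{1_1} all iterated loop spaces of $\Homeo_\partial(W)$ are therefore metrizable and locally contractible. They are Dold spaces by \cite[2.5]{SV}. Now apply \ref{1_4}.
\hfill$\square$

\end{document}
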